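\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\CC{\widehat{\mathbb{C}}}
\def\DD{\mathbb{D}}
\def\mcE{\mathcal{E}}
\def\mcD{\mathcal{D}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}
\title[Discrete energies on subdivision graphs]{Convergence of discrete energies on the subdivision graphs of a rational map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F10, 31C20; Secondary 30C85, 52C26, 60F17}
\keywords{$\Gamma$-convergence, combinatorial modulus, finite subdivision rule, invariance principle, circle packing}

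\begin{abstract}
We pull back a cell decomposition of the sphere by the iterates of a postcritically finite rational map without periodic critical points. Unless the map is a Latt\`es map, the discrete energies on the resulting graphs $\Gamma$-converge to a constant multiple of the Dirichlet integral. It follows that Cannon's combinatorial modulus and the effective conductance of a quadrilateral converge to fixed multiples of its conformal modulus. The random walks converge to Brownian motion time changed by the measure of maximal entropy, and the circle packings converge to the conformal embedding. No symmetry is assumed.
\end{abstract}
\maketitle

\section{Introduction}
Discrete versions of the Riemann mapping theorem go back to the square tilings that Brooks, Smith, Stone and Tutte \cite{BSST} built from electrical networks. Two more versions appeared some fifty years later. Rodin and Sullivan \cite{RS} proved Thurston's conjecture that circle packings approximate conformal maps. Cannon \cite{Can} introduced the combinatorial modulus of a tiling, whose extremal weights again give square tilings \cite{CFP1,Sch}.

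Cannon's aim was to recover the conformal structure of a sphere from a recursively defined sequence of tilings. The model examples are finite subdivision rules \cite{CFP2}, such as the pentagonal rule \cite{BS} and the rules that generate snowballs \cite{Mey}, and many of them are realized by rational maps \cite{BM,CFKP}. Here the theory compares discrete and conformal moduli up to multiplicative constants, and so recovers the conformal structure up to a quasiconformal map \cite{BK,BM,Can,HP}. On the probabilistic side, Murugan \cite{Mur} proved sub-Gaussian heat kernel estimates for the walk on the snowball graph, and obtained a diffusion on the snowball as a time change of Brownian motion (see also \cite{KM}). Such estimates are stable under bounded perturbations, so they do not identify a scaling limit.

Exact limits are known in other settings. They hold when the embedding is adapted to the discrete structure, as for orthodiagonal maps \cite{GJN} and for circle packings \cite{HS}. For the infinite random maps with a scale-free ergodicity property studied in \cite{GMS}, the walk converges modulo time parametrization to a Brownian motion with some covariance. Kenyon and Stephenson \cite{KS} proved that the conformal tilings attached to Euclidean substitution tilings converge in shape, under a condition on the orientations of the tiles. On Sierpi\'nski carpets, reflection symmetry leads to uniqueness of the energy \cite{BBKT,Yang}, to convergence of resistances \cite{CC}, and to restoration of isotropy \cite{CCQ}.

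Let $f$ be a rational map of degree $d\geq2$ whose postcritical set $P$ is finite and which has no periodic critical point. An example is $f(z)=1+(\omega-1)/z^3$ with $\omega=e^{4\pi i/3}$ \cite{BM}. Let $G_0$ be a cell decomposition of the Riemann sphere $\CC$ whose vertices include $P$, and put
\[G_n=f^{-n}(G_0).\]
When $G_1$ refines $G_0$, these are the successive stages of a finite subdivision rule. In general $G_n$ is neither periodic nor symmetric, and neighbouring tiles have no prescribed geometric relation. We address two questions.\vspace{0.15cm}

\noindent\textbf{Q1}. \emph{Do the combinatorial modulus and the effective conductance of a quadrilateral in $G_n$ converge, and do the limits give its conformal modulus?}\vspace{0.15cm}

\noindent\textbf{Q2}. \emph{Do the random walk on $G_n$ and the circle packing of $G_n$ have limits that see the conformal structure of $\CC$?}\vspace{0.15cm}

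To our knowledge these questions have remained open, even for snowballs. We answer both positively for every $f$ that is not a Latt\`es map. Theorems \ref{thm-gamma} and \ref{thm-mod} answer Q1, with one constant factor common to all quadrilaterals, and Theorems \ref{thm-walk} and \ref{thm-pack} answer Q2. Some exception is needed, as Section 7 shows.

The plan of the proof comes from Cao's work \cite{Cao} on gaskets with an added rotated triangle. There, uniform two-sided estimates give subsequential $\Gamma$-limits of energies on varying spaces, the limits inherit self-similarity, and uniqueness of the self-similar form yields convergence of the whole sequence. Two steps must change here. Points have zero capacity on the sphere, so compactness of resistance metrics is replaced by the localization method of $\Gamma$-convergence \cite{AC,DM}. Also, Cannon's energy is not quadratic, so we cannot subtract forms as in \cite{BBKT,Cao}. Instead we show that a limit is a pullback under every iterate of $f$, and that this forces isotropy. That step adapts the blow-up argument for invariant line fields in \cite[Chapter 3]{McM} to fields that are not invariant.

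Section 2 treats general meshes on the sphere. Section 3 describes the graphs $G_n$ and states the main results. Section 4 contains the rigidity statement. We answer Q1 in Section 5 and Q2 in Section 6, and discuss the excluded maps in Section 7.

\section{Convergence of discrete energies}
Distances, balls $B(z,r)$, gradients and the area $|S|$ are spherical. We write $\mcD(u;U)=\int_U|\nabla u|^2$ and $\mcD(u)=\mcD(u;\CC)$. The notation $U'\Subset U$ means that the closure of $U'$ lies in $U$, so $\CC\Subset\CC$. Constants $c,C$ do not depend on $n$ and may change from line to line.

A \emph{cell decomposition} of $\CC$ consists of finitely many vertices, edges (closed arcs) and tiles (closed Jordan regions). The interiors of the cells partition $\CC$, and the boundary of each cell is a union of cells. The \emph{open star} of a vertex is the union of the interiors of the cells containing it.

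In this section $G_n$ is any sequence of cell decompositions. We denote its vertex set by $V_n$ and the real functions on $V_n$ by $l(V_n)$. For $u\in l(V_n)$ and a tile $X$, let $\osc_Xu$ be the oscillation of $u$ over the vertices of $X$. We assume the following.\vspace{0.15cm}

\noindent\textbf{(C1)}. \textit{The largest diameter $h_n$ of a tile tends to $0$, and $(\diam X)^2\leq C|\inte X|$ for every tile $X$.}

\noindent\textbf{(C2)}. \textit{Each tile $X$ carries the square $\Phi_X$ of a seminorm on $l(V_n\cap X)$, and $c(\osc_Xu)^2\leq\Phi_X(u)\leq C(\osc_Xu)^2$.}

\noindent\textbf{(C3)}. \textit{There is a smooth partition of unity $\{\psi_v\}_{v\in V_n}$ such that $\psi_v$ has compact support in the open star of $v$, and $\int_X(\sum_v|\nabla\psi_v|)^2\leq C$ for every tile $X$.}\vspace{0.15cm}

For $U$ open and $u\in l(V_n)$, put
\[\mcE_n(u;U)=\sum_{X\subset U}\Phi_X(u),\qquad \mcE_n(u)=\mcE_n(u;\CC),\qquad I_nu=\sum_vu(v)\psi_v.\]
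On a tile, $I_nu$ lies between the extreme values of $u$ at its vertices. By (C2) and (C3),
\begin{equation}\label{eq-lower}
\mcD(I_nu;X)\leq C\Phi_X(u).
\end{equation}
By (C1) and (C2), every $u\in C^1(\CC)$ satisfies
\begin{equation}\label{eq-upper}
\limsup_{n\to\infty}\mcE_n(u|_{V_n};U)\leq C\mcD(u;U).
\end{equation}
For $u_n\in l(V_n)$, we say that $u_n\to u$ in $L^2(U)$ if $I_nu_n\to u$ in $L^2(U)$.

If $\alpha$ is a measurable function on the unit tangent bundle with $c\leq\alpha\leq C$, we set
\[\mcD_\alpha(u;U)=\int_U\alpha\Big(z,\frac{\nabla u}{|\nabla u|}\Big)|\nabla u|^2,\]
and $\mcD_\alpha(u;U)=\infty$ if $u\notin W^{1,2}_{loc}(U)$.

\begin{definition}\label{def-gamma}
We say that $\mcE_n$ $\Gamma$-converges to $\mcD_\alpha$ if the following hold for all open sets $U'\Subset U$.

(a). If $u_n\to u$ in $L^2_{loc}(U)$, then $\mcD_\alpha(u;U)\leq\liminf_n\mcE_n(u_n;U)$.

(b). If $u\in W^{1,2}_{loc}(U)$, there are $u_n\to u$ in $L^2(U')$ with $\limsup_n\mcE_n(u_n;U')\leq\mcD_\alpha(u;U)$.
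\end{definition}

\subsection{A lemma about gluing}
The following is De Giorgi's averaging argument.

\begin{lemma}\label{lem-glue}
Let $U'\Subset U$ and $V'\Subset V$ be open. Suppose that $u_n\to u$ in $L^2(U)$, that $v_n\to u$ in $L^2(V)$, and that $\mcE_n(u_n;U)+\mcE_n(v_n;V)$ is bounded. Then there are $w_n\to u$ in $L^2(U'\cup V')$ such that $w_n=u_n$ in $U'$, $w_n=v_n$ outside a fixed compact subset of $U$, and
\[\mcE_n(w_n;U'\cup V')\leq\mcE_n(u_n;U)+\mcE_n(v_n;V)+o(1).\]
\end{lemma}
\begin{proof}
Fix a compact neighbourhood $K\subset U$ of $\overline{U'}$ and an integer $M$. Choose Lipschitz functions $\chi_1,\dots,\chi_M$ with values in $[0,1]$, equal to $1$ near $\overline{U'}$ and supported in $K$, such that the closures $S_i$ of $\{0<\chi_i<1\}$ are disjoint. Put $w=\chi_iu_n+(1-\chi_i)v_n$ on $V_n$.

Let $X\subset U'\cup V'$ be a tile. If $X$ misses $S_i$, then either $X\subset U$ and $w=u_n$ on $X$, or $X\subset V$ and $w=v_n$ on $X$. If $X$ meets $S_i$ and $n$ is large, then $X\subset U\cap V$, it meets no other $S_{i'}$, and
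\[\osc_Xw\leq\osc_Xu_n+\osc_Xv_n+C_M\diam X\cdot\max_X|u_n-v_n|.\]
For every $z\in X$ we have $\max_X|u_n-v_n|\leq|I_n(u_n-v_n)(z)|+\osc_Xu_n+\osc_Xv_n$. Hence (C1) gives
\begin{equation}\label{eq-glue}
\sum_{X\subset U\cap V}(\diam X)^2\max_X|u_n-v_n|^2\leq C\|I_n(u_n-v_n)\|^2_{L^2(U\cap V)}+Ch_n^2\to0.
\end{equation}
So for some $i=i(n)$ the tiles meeting $S_i$ contribute at most $C/M+o(1)$ to $\mcE_n(w;U'\cup V')$. On a tile $X$, the function $I_nw$ differs from $\chi_iI_nu_n+(1-\chi_i)I_nv_n$ by at most $\osc_X\chi_i\cdot\max_X|u_n-v_n|$, where the oscillation is now taken over all of $X$. Thus $w\to u$ in $L^2(U'\cup V')$ by \eqref{eq-glue}. Finally, let $M$ tend to infinity slowly with $n$.
\end{proof}

\subsection{Compactness}
We use the representation theorem of Buttazzo and Dal Maso \cite[Theorem 9.1]{BD} in the following form. Let $F(u,U)$ be defined for $u\in W^{1,2}(\Omega)$ and open subsets $U$ of a disc $\Omega$. Suppose it depends only on $u|_U$, is a measure in $U$, is unchanged by adding constants to $u$, is weakly lower semicontinuous in $u$, and satisfies $0\leq F(u,U)\leq C\mcD(u;U)$. Then $F(u,U)=\int_Ua(z,\nabla u)$, where $a$ is measurable in $z$ and continuous in its second variable.

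\begin{theorem}\label{thm-compact}
Assume (C1)--(C3). Every subsequence of $\mcE_n$ has a further subsequence that $\Gamma$-converges to some $\mcD_\alpha$, with $\alpha(z,\cdot)$ continuous for almost every $z$.
\end{theorem}
\begin{proof}
For $u\in W^{1,2}(\CC)$, let $F'(u,U)$ and $F''(u,U)$ be the infima of $\liminf\mcE_n(u_n;U)$ and $\limsup\mcE_n(u_n;U)$ over all $u_n\to u$ in $L^2(U)$. Both are increasing in $U$ and lower semicontinuous in $L^2(U)$, and the infima are attained. By \cite[Theorem 8.5]{DM} and a diagonal argument, we may assume that $F'=F''$ whenever $U$ is a finite union of discs from a countable base. Then
\[F(u,U):=\sup_{U'\Subset U}F'(u,U')=\sup_{U'\Subset U}F''(u,U').\]
As a function of $U$, this is increasing, inner regular and superadditive on disjoint sets. It is subadditive by Lemma \ref{lem-glue}. So it is a measure, by the De Giorgi--Letta criterion \cite[Theorem 14.23]{DM}.

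By \eqref{eq-lower}, \eqref{eq-upper} and the density of $C^1$, we have $c\mcD\leq F\leq C\mcD$. Weak lower semicontinuity follows from Rellich's theorem, and $F(tu+s,U)=t^2F(u,U)$ for real $s,t$. The representation theorem, applied in coordinate discs, gives $F=\mcD_\alpha$.

Finally, if $u_n\to u$ in $L^2_{loc}(U)$ with bounded energy along a subsequence, then $u\in W^{1,2}_{loc}(U)$ by \eqref{eq-lower}. On each $U'\Subset U$, such a function agrees with an element of $W^{1,2}(\CC)$. This gives (a) and (b).
\end{proof}

\noindent\textbf{Remark.} If all these subsequential limits coincide, then the whole sequence $\Gamma$-converges. See \cite[Proposition 8.3]{DM}.

\section{A review of the graphs $G_n$}
From now on $f$, $P$ and $G_0$ are as in the introduction. The Julia set of $f$ is $\CC$. An orbit passes through each critical point at most once, so the local degrees of all iterates are bounded by some $q_0$. For $p\in P$, let $\nu(p)$ be the least common multiple of the degrees $\deg(f^i,z)$ with $f^i(z)=p$. The map $f$ is a \emph{Latt\`es map} exactly when
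\begin{equation}\label{eq-lattes}
\sum_{p\in P}\Big(1-\frac1{\nu(p)}\Big)=2,
\end{equation}
see \cite[Chapter 3]{BM}. In the example of the introduction, $\nu$ takes the values $3,9,9$, so that map is not of this type.

The preimage $G_n=f^{-n}(G_0)$ is a cell decomposition, and $f^n$ maps each of its cells homeomorphically onto a cell of $G_0$ \cite[Chapter 5]{BM}. For each tile $Y$ of $G_0$, fix the square $\Phi_Y$ of a seminorm on $l(V_0\cap Y)$ that vanishes exactly on the constants. For a tile $X$ of $G_n$, put
\[\Phi_X(u)=\Phi_{f^nX}\big(u\circ(f^n|_X)^{-1}\big).\]
There are two main examples.

\noindent1. \emph{Networks.} Give each edge $e$ of $G_0$ a conductance $c(e)>0$, and lift the conductances to $G_n$. Take $\Phi_X(u)=\frac12\sum_{e\subset X}c(e)(u(e^+)-u(e^-))^2$, where $e^\pm$ are the ends of $e$. Then $\mcE_n$ is the usual energy of the network.

\noindent2. \emph{Cannon's energy.} Take $\Phi_X(u)=(\osc_Xu)^2$.\vspace{0.15cm}

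Choose finitely many M\"obius maps $\chi_i$ such that $\chi_i(\overline\DD)\cap P\subset\{\chi_i(0)\}$ and the discs $\chi_i(\frac12\DD)$ cover $\CC$. Each component of $f^{-n}(\chi_i(\DD))$ is the image of a conformal map $\varphi$ on $\DD$ with
\[f^n(\varphi(\zeta))=\chi_i(\zeta^q),\qquad q\leq q_0.\]
We call $\varphi$ an \emph{$n$-chart}, and $\varphi(\{|\zeta|^q<\frac12\})$ its \emph{core}. Let $\ell(\varphi)$ be the spherical derivative of $\varphi$ at $0$. The cores cover $\CC$ with bounded multiplicity. Since $f$ expands its orbifold metric \cite[\S19]{Mil}, the diameters of the images of the $n$-charts tend to $0$ uniformly. By Koebe's distortion theorem, $\varphi$ multiplies distances by a factor comparable to $\ell(\varphi)$ on each compact subset of $\DD$.

\begin{lemma}\label{lem-geom}
(a). Conditions (C1)--(C3) hold.

(b). $|f^{-n}(S)|\leq C|S|^{1/q_0}$ for every Borel set $S$.

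(c). Let $B\subset\CC\setminus P$ be a closed disc. The diameters of the sets $g(B)$, where $g$ is a branch of $f^{-n}$, tend to $0$ uniformly. Given $z_0\in\CC$, there are such branches $g_n$ and numbers $r_n\to0$ with $g_n(B)\subset B(z_0,r_n)$ and $|g_n'|\asymp r_n$ on $B$. The constants here depend on $B$.
\end{lemma}
\begin{proof}
Suppose the cores of two $n$-charts share a point $z$. For a fixed small $\varepsilon$, the component of $f^{-n}(B(f^nz,\varepsilon))$ containing $z$ has diameter comparable to both values of $\ell$. So these values are comparable. It follows that if a connected set is covered by a bounded number of cores, then all cores meeting it have comparable $\ell$, and its diameter is at most $C\ell$.

(a). A tile of $G_0$ is a finite union of connected sets, each inside some $\chi_i(\frac12\DD)$. So a tile $X$ of $G_n$ is covered by a bounded number of cores, and $\diam X\leq C\ell$. The interior of $f^nX$ contains a fixed disc lying in some $\chi_i(\frac12\DD)$, and its lift to $X$ has area at least $c\ell^2$. This proves (C1). Condition (C2) holds because $G_0$ is finite. For (C3), choose the partition of unity for $G_0$, and let $\psi_v=\psi_{f^nv}\circ f^n$ on the open star of $v\in V_n$. The bound follows from conformal invariance.

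(b). The part of $f^{-n}(S)$ in the core of $\varphi$ has area at most $C\ell(\varphi)^2|S|^{1/q_0}$, and $\sum_\varphi\ell(\varphi)^2\leq C$.

(c). Each $g(B)$ is covered by a bounded number of cores, and $|g'|\asymp\ell$ on $B$ because $B$ avoids $P$. Lift a shortest arc from $f^n(z_0)$ to the centre of $B$, starting at $z_0$, and let $g_n$ be the branch through its endpoint. The lifted arc together with $g_n(B)$ is again covered by a bounded number of cores.
\end{proof}

\subsection{Main results}
In the four theorems below, $f$ is not a Latt\`es map.

\begin{theorem}\label{thm-gamma}
There is a constant $\sigma\in(0,\infty)$, depending on $f$, $G_0$ and the $\Phi_Y$, such that $\mcE_n$ $\Gamma$-converges to $\sigma\mcD$.
\end{theorem}

A \emph{quadrilateral} is a closed Jordan region $Q$ with two disjoint closed boundary arcs $Q_0,Q_1$. There is a conformal map onto a rectangle $[0,1]\times[0,\Mod Q]$ that sends $Q_j$ to the side above $j$. Let $h_Q$ be its real part. For large $n$ define
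\[\Mod_nQ=\min\sum_{X\cap\inte Q\neq\emptyset}\Phi_X(u),\]
where the minimum is over $u\in l(V_n)$ with $u(v)=j$ whenever the open star of $v$ meets $Q_j$.

Suppose that $Q,Q_0,Q_1$ are unions of cells. For a network, $\Mod_nQ$ is the effective conductance between $Q_0$ and $Q_1$, with the edges of $\partial Q$ counted at half weight. For Cannon's energy, it is the combinatorial modulus: the least value of $\sum\rho(X)^2$ over weights $\rho\geq0$ that give length at least $1$ to every chain of intersecting tiles of $Q$ from $Q_0$ to $Q_1$. Indeed, one passes from $u$ to $\rho(X)=\osc_Xu$, and from $\rho$ to the $\rho$-distance from $Q_0$ truncated at $1$.

\begin{theorem}\label{thm-mod}
For every quadrilateral $Q$, we have $\Mod_nQ\to\sigma\Mod Q$. Any minimizers converge to $h_Q$ in $L^2_{loc}(\inte Q)$.
\end{theorem}

Let $\mu$ be the measure of maximal entropy of $f$. It has full support and satisfies $f^*\mu=d\cdot\mu$. Moreover $d^{-n}(f^n)^*\mu_0\Rightarrow\mu$ for every probability measure $\mu_0$, as $f$ has no exceptional point \cite{FLM,Lyu}. Let $W$ be Brownian motion on $\CC$ with generator $\sigma\Delta$, let $A$ be its additive functional with Revuz measure $\mu$, and put $Y_t=W_{A^{-1}(t)}$. We will see that $Y$ is a Feller diffusion.

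\begin{theorem}\label{thm-walk}
In the case of a network, let $Z^n$ be the random walk on $G_n$ with the conductances $c(e)$, and put $\kappa=2\sum_{e\in G_0}c(e)$. If $Z^n$ starts at $v_n\in V_n$ and $v_n\to z$, then $(Z^n_{\lfloor\kappa d^nt\rfloor})_{t\geq0}$ converges in law in the Skorohod topology to $Y$ started at $z$.
\end{theorem}

\begin{theorem}\label{thm-pack}
Suppose that every $G_n$ is a simplicial triangulation. Then the circle packings $\{D_v\}_{v\in V_n}$ of $\CC$ with nerve $G_n$ can be normalized by M\"obius maps so that
\[\max_{v\in V_n}\ \max_{z\in D_v}\ \dist(z,v)\to0.\]
\end{theorem}

\noindent\textbf{Remark.} The hypothesis of Theorem \ref{thm-pack} holds if $G_0$ is a simplicial triangulation in which no edge joins two points of $P$. In that case, both ends of a double edge of $G_n$ would be critical for $f^n$, which is impossible.

\section{Rigidity of pulled back fields}
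Let $m\in\mathbb{Z}$. A \emph{field of weight $m$} is given in each holomorphic coordinate by a complex function $\phi$. It transforms under coordinate changes, and under holomorphic maps $g$, by
\[g^*\phi=(\phi\circ g)\Big(\frac{g'}{|g'|}\Big)^m.\]

\begin{proposition}\label{prop-rigid}
Suppose that $f$ is not a Latt\`es map. Let $\phi_0,\phi_1,\dots$ be bounded measurable fields of weight $m$ with $\phi_k=f^*\phi_{k+1}$ almost everywhere. Then $\phi_0$ is almost everywhere constant if $m=0$, and vanishes almost everywhere if $m\neq0$.
\end{proposition}
\begin{proof}
Let $z_0\in\mathbb{C}$ be a Lebesgue point of $\phi_0$. Let $B\subset\CC\setminus P$ be a closed disc, and take $g_k,r_k$ from Lemma \ref{lem-geom} (c). Then $\phi_k=g_k^*\phi_0$ on $B$, and
\[\int_B|\phi_0\circ g_k-\phi_0(z_0)|\leq Cr_k^{-2}\int_{B(z_0,r_k)}|\phi_0-\phi_0(z_0)|\to0.\]
If $m=0$, this says that $\phi_k\to\phi_0(z_0)$ in $L^1(B)$. The sequence $\phi_k$ does not depend on $z_0$, so $\phi_0$ is constant.

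Let $m\neq0$, and suppose that $\phi_0(z_0)\neq0$. The holomorphic functions $g_k'/r_k$ are bounded above and below in modulus. By Montel's theorem and a diagonal argument over a countable family of discs, we obtain the following.
\begin{itemize}
\item[$(*)$] Every subsequence of $(\phi_k)$ has a further subsequence that converges in $L^1_{loc}(\CC\setminus P)$ to a continuous field without zeros.
\end{itemize}
Let $b=\lim_j\phi_{k_j}$ be such a limit. For each $i$, we have $(f^i)^*b=\lim_j\phi_{k_j-i}$ off $f^{-i}(P)$. Applying $(*)$ to this shifted sequence, we see that $(f^i)^*b$ extends to a continuous field without zeros on $\CC\setminus P$.

Write the winding number of $b$ around $p\in P$ as $m(\theta(p)-1)$. These winding numbers add up to $-2m$, as one sees by using the coordinate $1/z$ near a point outside $P$. Hence
\begin{equation}\label{eq-index}
\sum_{p\in P}(1-\theta(p))=2.
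\end{equation}
Suppose that $f^i(z)=p$ with local degree $q$. In coordinates where $f^i$ is $\zeta\mapsto\zeta^q$, the field $(f^i)^*b$ has winding number
\[qm(\theta(p)-1)+m(q-1)=m(q\theta(p)-1).\]
If $z\notin P$, this number is zero, so $q=1/\theta(p)$.

Every point has an iterated preimage outside $P$, since backward orbits are infinite. Local degrees multiply under composition. So every degree $\deg(f^i,z)$ with $f^i(z)=p$ divides $1/\theta(p)$, and the value $1/\theta(p)$ occurs. Thus $\nu(p)=1/\theta(p)$, and \eqref{eq-index} becomes \eqref{eq-lattes}. This is a contradiction.
\end{proof}

\section{Existence and uniqueness of the limit}
We prove Theorem \ref{thm-gamma} in two steps. We first show that every subsequential limit is a multiple of $\mcD$, and then that the multiple is always the same.

\subsection{Proof of the isotropy}
Take any sequence $n_j\to\infty$. By Theorem \ref{thm-compact} and a diagonal argument, we may assume that $\mcE_{n_j-k}$ $\Gamma$-converges to some $\mcD_{\alpha_k}$ for every $k\geq0$.

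Let $U$ be a disc such that $f$ is injective near $\overline U$. Then $f$ matches the tiles of $G_n$ in $U$ with the tiles of $G_{n-1}$ in $f(U)$, and
\[\mcE_n(u\circ f;U)=\mcE_{n-1}(u;f(U)),\qquad I_n(u\circ f)=(I_{n-1}u)\circ f.\]
Near $\overline U$, every function on $V_n$ has the form $u\circ f$. Apply Definition \ref{def-gamma} (a) to one of the sequences $\mcE_{n_j-k}$, $\mcE_{n_j-k-1}$ and (b) to the other, in both orders, and let $U'$ increase to $U$. For smooth $u$ this gives
\[\mcD_{\alpha_k}(u\circ f;U)=\mcD_{\alpha_{k+1}}(u;f(U)).\]
Now let $u\circ f$ be linear in a local coordinate, and shrink $U$. By conformal invariance of the Dirichlet integral,
\[\alpha_k(z,e^{it})=\alpha_{k+1}\Big(f(z),e^{it}\frac{f'(z)}{|f'(z)|}\Big)\]
for almost every $z$ and all $t$.

The $m$-th Fourier coefficient of $t\mapsto\alpha_k(z,e^{it})$ is therefore a field $\phi_k$ of weight $m$ with $\phi_k=f^*\phi_{k+1}$. By Proposition \ref{prop-rigid}, $\alpha_0$ is a constant. So $\mcE_{n_j}$ $\Gamma$-converges to $\sigma\mcD$ for some $\sigma\in(0,\infty)$.

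\subsection{Proof of the uniqueness}
Suppose that $\mcE_{n_j}$ and $\mcE_{n'_j}$ $\Gamma$-converge to $\sigma\mcD$ and $\sigma'\mcD$. By symmetry it suffices to show that $\sigma'\leq\sigma$. We will copy almost optimal functions from one level of the first sequence to all higher levels.

Fix $\eta>0$. Choose finitely many disjoint closed discs $B_i\subset\mathbb{C}\setminus P$ with $|\CC\setminus\bigcup B_i|<\eta$. Let $z_i$ be the centre of $B_i$, and let $B_i^+\subset\mathbb{C}\setminus P$ be a larger concentric closed disc. Put
\[\mathcal{H}_i=\{\operatorname{Re}\gamma:\ \gamma\text{ is univalent in }\inte B_i^+,\ \gamma(z_i)=0,\ |\gamma'(z_i)|=1\}.\]
This family is compact in $C^1$ on a neighbourhood of $B_i$, and $\mcD(h;B_i)$ is bounded below on it.

\vspace{0.1cm}\noindent\textit{Claim. If $n=n_j$ is large,} then for each $i$ and $h\in\mathcal{H}_i$ there is $w_h\in l(V_n\cap B_i)$ with the following properties. It equals $h$ at all vertices in $B_i$ of tiles not contained in $\inte B_i$. It is bounded uniformly in $h$, and
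\begin{equation}\label{eq-cell}
\mcE_n(w_h;\inte B_i)\leq(\sigma+\eta)\mcD(h;B_i).
\end{equation}

For a single $h$, take the sequence given by Definition \ref{def-gamma} (b), with $U'=\inte B_i$ and $U$ slightly larger. Glue it by Lemma \ref{lem-glue} to $h|_{V_n}$ on a thin annulus around $\partial B_i$. By \eqref{eq-upper}, this gives \eqref{eq-cell} with $\eta/2$ in place of $\eta$ for large $j$. Do this for all $h'$ in a fine finite net of $\mathcal{H}_i$, and put $w_h=w_{h'}+(h-h')$ for $h$ near $h'$. The claim follows, because $\mcE_n^{1/2}$ is a seminorm and $\mcE_n(h-h';\inte B_i)\leq C\|h-h'\|^2_{C^1}$.

Fix such an $n$. We take it so large that the union $S$ of the tiles of $G_n$ lying in no $\inte B_i$ has $|S|<\eta$. Let $u$ be a smooth function equal to $\operatorname{Re}z$ on $2\DD$. For large $k$, consider all branches $g$ of $f^{-k}$ on the discs $B_i^+$ such that $g(B_i)$ meets $\DD$. The sets $g(B_i)$ are disjoint, and the sets $g(B_i^+)$ have uniformly small diameters. We can write
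\[u\circ g=u(g(z_i))+|g'(z_i)|\,h,\qquad h\in\mathcal{H}_i.\]
Define $u_{n+k}\in l(V_{n+k})$ to be $u(g(z_i))+|g'(z_i)|\,w_h\circ f^k$ on each such $g(B_i)$, and to be $u$ elsewhere. Then $I_{n+k}u_{n+k}\to u$ uniformly as $k\to\infty$.

A tile of $G_{n+k}$ in $\DD$ either lies in some $g(\inte B_i)$, or lies in $f^{-k}(S)$ and has $u_{n+k}=u$ at its vertices. By \eqref{eq-cell}, (C1) and Lemma \ref{lem-geom} (b),
\[\begin{aligned}
\mcE_{n+k}(u_{n+k};\DD)&\leq(\sigma+\eta)\sum_{i,g}\mcD(u;g(B_i))+C|f^{-k}(S)|\\
&\leq(\sigma+\eta)(\pi+o(1))+C\eta^{1/q_0}.
\end{aligned}\]
Here $C$ does not depend on $\eta$. Take $n+k=n'_j$ and use Definition \ref{def-gamma} (a). We get $\sigma'\pi\leq(\sigma+\eta)\pi+C\eta^{1/q_0}$, and so $\sigma'\leq\sigma$. By the remark after Theorem \ref{thm-compact}, Theorem \ref{thm-gamma} follows.

\subsection{Moduli of quadrilaterals}
\begin{proof}[Proof of Theorem \ref{thm-mod}]
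Let $M=\Mod Q$. By the Schoenflies theorem, the conformal map $[0,1]\times[0,M]\to Q$ extends to a homeomorphism $\Psi$ of $\CC$. Let
\[Q^\varepsilon=\Psi([\varepsilon,1-\varepsilon]\times[-\varepsilon,M+\varepsilon]),\qquad U=\Psi((-\varepsilon,1+\varepsilon)\times(-\varepsilon,M+\varepsilon)).\]
The boundary parametrizations of $Q^\varepsilon$ converge uniformly to that of $Q$, so $\Mod Q^\varepsilon\to M$ by Rad\'o's theorem \cite[Chapter 2]{Pom}.

Truncate $(h_{Q^\varepsilon}-\varepsilon)/(1-2\varepsilon)$ to $[0,1]$, and extend it by $0$ and $1$ to $U$. The result $u$ is locally Lipschitz, equals $j$ near $Q_j$, and has $\mcD(u;U)\leq(1-2\varepsilon)^{-2}\Mod Q^\varepsilon$. Take the sequence given by Definition \ref{def-gamma} (b) on a neighbourhood of $Q$, and glue it by Lemma \ref{lem-glue} to the constant $j$ near $Q_j$. Letting $\varepsilon\to0$, we obtain $\limsup\Mod_nQ\leq\sigma M$.

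Conversely, let $u_n$ be minimizers. Then $I_nu_n=j$ on $Q_j$, and $\mcD(I_nu_n;\inte Q)$ is bounded by \eqref{eq-lower}. So the functions $(I_nu_n)\circ\Psi$ are bounded in $W^{1,2}$ of the rectangle, with traces $0$ and $1$ on its vertical sides. Any weak limit $u\circ\Psi$ has the same traces. Along the corresponding subsequence,
\[\sigma M\leq\sigma\mcD(u;\inte Q)\leq\liminf\Mod_nQ.\]
Hence $\Mod_nQ\to\sigma M$, and equality forces $u=h_Q$.
\end{proof}

\section{Random walks and circle packings}
In Sections 6.1 and 6.2, $\mcE_n$ is the energy of a network. Let $\Pi_n$ be the transition operator of $Z^n$, and put
\[\mu_n(v)=\frac1{\kappa d^n}\sum_{e\ni v}c(e),\qquad L_n=\kappa d^n(\Pi_n-1).\]
Then $\mcE_n(u,w)=-\int(L_nu)w\,d\mu_n$. Also $\mu_n=d^{-n}(f^n)^*\mu_0$, so $\mu_n\Rightarrow\mu$.

\subsection{Estimates}
\begin{lemma}\label{lem-est}
There is $s>0$ such that the following hold.

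(a). $\mu(B(z,r))\leq Cr^s$.

(b). $\|u\|_{L^4(\mu_n)}\leq C\|I_nu\|_{W^{1,2}}$. If $I_nu_n$ is bounded in $W^{1,2}$ and tends to $0$ in $L^2(\CC)$, then $\|u_n\|_{L^2(\mu_n)}\to0$.

(c). If $h_n\leq r\leq\frac12$ and $H\subset V_n\cap B(z,r)$, then the mean exit time of $Z^n$ from $H$ is at most $Cd^nr^{s/2}$.
\end{lemma}
\begin{proof}
(a). Let $\Lambda\geq2$ be a Lipschitz constant of $f$. If $\Lambda^jr$ is less than a fixed small constant, then $B(z,r)$ lies in a single $j$-chart. So $f^j$ is at most $q_0$-to-one there, and $\mu(B(z,r))\leq q_0d^{-j}$. Take $s=\log d/\log\Lambda$.

(b). The function $I_nu$ equals $u(v)$ on the lift at $v$ of a fixed small disc around $f^nv$. This lift has $\mu$-measure at least $c\mu_n(v)$. So $\|u\|_{L^p(\mu_n)}\leq C\|I_nu\|_{L^p(\mu)}$ for $p=2,4$.

By Adams' trace inequality \cite{Ad}, any measure satisfying (a) has $\|w\|_{L^4(\mu)}\leq C\|w\|_{W^{1,2}}$ for smooth $w$. This proves the first assertion. Now apply this inequality and H\"older's inequality to $\xi_iw$, where $\sum\xi_i^2=1$ and each $\xi_i$ is smooth and supported in a ball of radius $r$. Summing over $i$ gives
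\[\|w\|^2_{L^2(\mu)}\leq Cr^{s/2}\mcD(w)+C_r\|w\|^2_{L^2(\CC)},\]
and the second assertion follows.

(c). Let $T$ be the mean exit time divided by $\kappa d^n$, so that $-L_nT=1$ on $H$. For $t\geq0$ put $w=(T-t)^+$. Since $I_nw$ vanishes on a hemisphere, (b) and \eqref{eq-lower} give
\[c\|w\|^2_{L^4(\mu_n)}\leq\mcE_n(w)\leq\mcE_n(T,w)=\int w\,d\mu_n\leq\|w\|_{L^4(\mu_n)}\,\mu_n(T>t)^{3/4}.\]
Thus $y(t)=\int(T-t)^+d\mu_n$ satisfies $y\leq C\mu_n(T>t)^{3/2}=C(-y')^{3/2}$. Integrating,
\[\max T\leq Cy(0)^{1/3}\leq C\mu_n(H)^{1/2}\leq C\mu(B(z,3r))^{1/2}.\qedhere\]
\end{proof}

By (a), $\mu$ has bounded potentials. So $A$ is defined for every starting point \cite[Section 5.1]{FOT}, and $A_\infty=\infty$ by recurrence.

\begin{lemma}\label{lem-clock}
From every starting point, $A$ is almost surely strictly increasing. Hence $Y$ is a strong Markov process with continuous paths and $Y_0=W_0$.
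\end{lemma}
\begin{proof}
Let $z$ lie in the core of an $n$-chart $\varphi$. Let $\tau$ be the exit time of $W$ from $\varphi(\DD)$, and put $h(x)=\mathbb{E}_xA_\tau$. By conformal invariance, $d^nh\circ\varphi$ is the Green potential in $\DD$ of the pullback of $\mu$ under $\zeta\mapsto\chi_i(\zeta^q)$. There are finitely many such potentials. Each is bounded, and is bounded below by a positive constant on compact sets. Hence $h(z)\geq c\sup h$.

Kac's formula gives $\mathbb{E}_zA_\tau^2\leq2h(z)\sup h$, so $\mathbb{P}_z(A_\tau>0)\geq c/2$. Letting $n\to\infty$, Blumenthal's law shows that $A_t>0$ for all $t>0$. The Markov property at rational times completes the proof.
\end{proof}

\subsection{Convergence of resolvents}
We identify the limits of the resolvents as minimizers, as in \cite[Theorem 2.17]{Cao}. Let $R_\lambda$ be the resolvent of $Y$.

\begin{proposition}\label{prop-res}
Let $\lambda>0$, $g\in C(\CC)$ and $u_n=(\lambda-L_n)^{-1}g$. Then $R_\lambda g$ is continuous, and $\max_{V_n}|u_n-R_\lambda g|\to0$.
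\end{proposition}
\begin{proof}
The quantities $\|u_n\|_\infty$, $\|L_nu_n\|_\infty$ and $\mcE_n(u_n)$ are bounded. We first prove equicontinuity. Fix $z$ and a small $r$, and let $h_n\leq r/2$. Let $O(t)$ be the sum of $\osc_Xu_n$ over the tiles meeting $\partial B(z,t)$. By the Cauchy--Schwarz inequality and (C1),
\[\int_r^{\sqrt r}O(t)\frac{dt}t\leq\sum_X\osc_Xu_n\,\frac{\diam X}{\dist(z,X)}\leq C\Big(\log\frac1r\Big)^{1/2},\]
where the sum is over the tiles meeting one of these circles. So $O(t)\leq C(\log\frac1r)^{-1/2}$ for some $t\in[r,\sqrt r]$.

Let $\Sigma$ be the set of vertices of the tiles meeting $\partial B(z,t)$. The union of these tiles is connected, so $u_n$ oscillates by at most $O(t)$ on $\Sigma$. A walk started in $B(z,t)$ meets $\Sigma$ no later than it leaves that ball. By optional stopping and Lemma \ref{lem-est} (c), the oscillation of $u_n$ on $V_n\cap B(z,r)$ is at most
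\[C\Big(\log\frac1r\Big)^{-1/2}+Cr^{s/4}.\]
Consequently, every subsequence has a further one along which $I_nu_n$ converges uniformly to some $u\in C(\CC)\cap W^{1,2}$.

The function $u_n$ minimizes $J_n(w)=\mcE_n(w)+\int(\lambda w^2-2gw)\,d\mu_n$. Let $J$ be the same expression with $\sigma\mcD$ and $\mu$. For smooth $w$, take $w_n$ from Definition \ref{def-gamma} (b) with $U'=U=\CC$. Lemma \ref{lem-est} (b) gives $\|w_n-w\|_{L^2(\mu_n)}\to0$. By Theorem \ref{thm-gamma},
\[J(u)\leq\liminf J_n(u_n)\leq\limsup J_n(w_n)\leq J(w).\]
By mollification, $u$ minimizes $J$ on $C(\CC)\cap W^{1,2}$. Therefore $-\sigma\Delta u=(g-\lambda u)\mu$ in the sense of distributions.

Integrate this equation against the heat kernel. Since $u$ is continuous, we find that $u(W_t)+\int_0^t(g-\lambda u)(W)\,dA$ is a martingale from every starting point. Hence so is the bounded process
\[e^{-\lambda A_t}u(W_t)+\int_0^te^{-\lambda A}g(W)\,dA.\]
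Letting $t\to\infty$ gives $u=R_\lambda g$. The limit does not depend on the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-walk}]
By Proposition \ref{prop-res}, $R_\lambda$ preserves $C(\CC)$. By Lemma \ref{lem-clock}, $\lambda R_\lambda g\to g$ pointwise as $\lambda\to\infty$. So the range of $R_\lambda$ is dense, and $Y$ is a Feller process. Let $L$ be its generator.

Each $u=R_1g$ in the domain of $L$ is the uniform limit of $u_n=(1-L_n)^{-1}g$, and $L_nu_n=u_n-g\to Lu$ uniformly. For Markov chains approximating a Feller process, such convergence of the generators and convergence of the initial laws imply convergence in the Skorohod topology \cite[Theorems 1.6.5 and 4.2.12]{EK}.
\end{proof}

\subsection{Circle packings}
Here the Beltrami coefficient takes the place of $\alpha$. We use the following consequence of the theorem of He and Schramm \cite{HS}. Consider two sequences of packings in Jordan domains $\Omega,\Omega'$, such that at each stage both have the same nerve, a triangulated closed disc. Suppose that the diameters of the discs tend to $0$, and that the boundary discs approach $\partial\Omega$ and $\partial\Omega'$. If the correspondence between the discs converges locally uniformly to an orientation preserving homeomorphism $\Omega\to\Omega'$, then this homeomorphism is conformal.

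\begin{proof}[Proof of Theorem \ref{thm-pack}]
An isotopy of $G_0$ fixing $V_0$ changes neither $V_n$ nor the combinatorics of $G_n$. So we may assume that a quasiconformal map carries $(\CC,G_0)$ onto the corresponding surface of equilateral triangles. It lifts to every level with the same dilatation.

Realize the packing of $G_n$ in the plane, with the three discs of one tile equal and all others in the interstice between them. The vertex degrees are bounded. So, by the ring lemma \cite{RS}, the triangles spanned by the centres have angles bounded below. Map the equilateral triangles affinely onto them, and use a fixed quasiconformal map for the outer tile. After a M\"obius normalization, we obtain uniformly quasiconformal maps $\vartheta_n$ of $\CC$ that fix $0,1,\infty$, such that $D_v$ lies in the image of the closed star of $v$.

Given any sequence $n_j\to\infty$, we may assume that $\vartheta_{n_j-k}$ converges uniformly to a quasiconformal map $\Theta_k$ for every $k\geq0$. By equicontinuity, the diameters of the $D_v$ tend to $0$.

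Let $B$ be an open disc near which $f$ is injective, and let concentric discs $B_j$ increase slowly to $B$. Take the tiles of $G_{n_j-k}$ in $B_j$ that can be reached from a tile at the centre by crossing edges of such tiles. Their union is a closed disc, since any Jordan curve in it bounds a subset of $B_j$. The map $f$ sends it isomorphically onto a subcomplex of $G_{n_j-k-1}$. The corresponding packings fill $\Theta_k(B)$ and $\Theta_{k+1}(f(B))$. So $\Theta_{k+1}\circ f\circ\Theta_k^{-1}$ is conformal on $\Theta_k(B)$.

The Beltrami coefficients $\phi_k$ of $\Theta_k$ are therefore fields of weight $-2$ with $\phi_k=f^*\phi_{k+1}$. By Proposition \ref{prop-rigid}, $\Theta_0$ is a M\"obius map, and hence the identity. Thus $\vartheta_n$ tends to the identity uniformly, and the theorem follows.
\end{proof}

\section{About the excluded maps}
Theorems \ref{thm-gamma} and \ref{thm-mod} can fail for Latt\`es maps. View $\CC$ as two unit squares glued along their boundaries, and let $f$ be induced by $z\mapsto2z$. If $G_0$ consists of the two squares, then $G_n$ is the square grid of mesh $2^{-n}$. Give conductance $a$ to the horizontal edges and $b\neq a$ to the vertical ones. At every level, the conductances across a square in the two directions are $a$ and $b$, although both conformal moduli equal $1$. This is the case in which \eqref{eq-index} has the solution $\theta=1/\nu$.

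If $f$ has a periodic critical point, the vertex degrees of $G_n$ are unbounded and the charts of Section 3 have unbounded degree, so our proof does not apply. Finally, since the argument rests on compactness, it gives neither the value of $\sigma$ nor a rate of convergence.

\end{document}
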